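\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\myint}{\operatorname{int}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\oi}[1]{\mathopen{]}#1\mathclose{[}}

\begin{document}

\title{Trichotomy for definably complete structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Peterzil--Starchenko trichotomy from o-minimal structures to definably complete expansions of dense linear orders. Call a point wild if a monotone definable family of nowhere dense sets has dense union near it. A point which is not wild is trivial, or carries a definable local group for which all continuous definable functions are generically affine, or lies in an interval carrying a definable real closed field. The trichotomy holds at every point when the structure is locally o-minimal, d-minimal, NIP or $\mathrm{NTP}_2$. No group operation is assumed, the universe is arbitrary, and the o-minimal theorem is not used.

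We deduce Zilber's principle for definably complete locally o-minimal structures. We also show that such a structure defines a real closed field on its whole universe if it expands an ordered group and defines a homeomorphism between a bounded and an unbounded interval.
\end{abstract}

\subjclass[2020]{Primary 03C64; Secondary 03C45}
\keywords{trichotomy, definably complete structure, locally o-minimal structure, d-minimal structure}

\maketitle

\section{Introduction}\label{sec:intro}

The trichotomy theorem of Peterzil and Starchenko \cite{PS} classifies o-minimal structures locally. Near each point, such a structure is trivial, is linear over a definable group operation, or expands a real closed field. Thus groups and fields need not be postulated: the geometry of the definable sets produces them.

Much of the topology of o-minimal structures has been carried over to larger classes. Let $\mathcal M=(M,<,\ldots)$ expand a dense linear order without endpoints. It is \textit{definably complete} if each definable subset of $M$ has a supremum and an infimum in $M\cup\{\pm\infty\}$ \cite{M}. It is \textit{locally o-minimal} if each definable subset of $M$ agrees, near any given point, with a finite union of points and intervals \cite{TV,S,FKK}. In a \textit{d-minimal} structure, each definable subset of $M$ is the union of an open set and finitely many discrete sets \cite{M2,Fo}. Structures of the last two kinds are \textit{noiseless}, that is, each definable subset of $M$ has interior or is nowhere dense. We ask whether the trichotomy also holds in these classes.

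Two earlier results point in this direction. Fujita \cite{Fu} introduced almost o-minimal structures and $\mathfrak X$-structures, and showed that their bounded definable sets are all definable in one o-minimal structure. From this and the o-minimal theory \cite{LP,PS} he obtained a dichotomy between piecewise linearity and a definable field, given an ordered group and a definable homeomorphism between a bounded and an unbounded interval. Hieronymi and Walsberg \cite[Theorem A]{HW} treated expansions of $(\mathbb R,<,+)$ of \textit{type A}, those in which no somewhere dense definable subset of $\mathbb R$ has a definable ordering of type $\omega$. They proved that either a field is definable on an interval or all continuous definable functions are generically affine.

Neither method applies in general. The second differentiates real functions, following \cite{MPP}. The first needs intervals on which the induced structure is o-minimal. For an example without such intervals, take a nonprincipal ultraproduct of the structures $(\mathbb R,<,+,E_n)$, where $E_n$ is the union of the lines $ny=kx$ for $k=0,\ldots,n$. It is definably complete and locally o-minimal, and it defines an infinite discrete subset of every interval.

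We prove the trichotomy for all definably complete structures, with one explicit exception. The notion of nontrivial point below comes from \cite{PS}.

\begin{definition}
A point $a\in M$ is \textit{nontrivial} if, for some open interval $I\ni a$, there is a definable continuous function $I^2\to M$ which is strictly monotone in each variable. Otherwise $a$ is \textit{trivial}.

A \textit{local loop at $a$} is such a function $*$ which is strictly increasing in each variable and satisfies $x*a=a*x=x$. It is a \textit{local group} if it is associative and commutative near $a$. Let $+$ be a local group at $a$, and let $f$ be a function on an open set $U$, with arguments and values near $a$. We say that $f$ is \textit{affine at $p\in U$} if
\[
f(x+t)-f(x)=f(x'+t)-f(x')
\]
for all $x,x'$ near $p$ and all $t$ near $(a,\ldots,a)$. It is \textit{generically affine} if the open set of such $p$ is dense in $U$.

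A \textit{field interval} is an open interval $I$ with definable operations which make $(I,<)$ an ordered real closed field.
\end{definition}

\begin{definition}
A point $a\in M$ is \textit{wild} if there is a definable family $(X_r)_{r\in J}$ of nowhere dense subsets of $M$, indexed by an open interval and either increasing or decreasing in $r$, whose union is dense in a neighborhood of $a$.
\end{definition}

\begin{theorem}[Trichotomy]\label{thm:main}
Let $\mathcal M$ be definably complete and let $a\in M$ be a point which is not wild. Exactly one of the following holds.
\begin{enumerate}
\item[(1)] The point $a$ is trivial.
\item[(2)] There are a local group at $a$ and an open interval $I\ni a$ such that, for all $n$, every definable continuous function from an open subset of $I^n$ into $I$ is generically affine.
\item[(3)] The point $a$ lies in a field interval.
\end{enumerate}
In case (2), every local group at $a$ has the stated property, and the word ``continuous'' can be omitted if $\mathcal M$ is noiseless.
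\end{theorem}

We make no assertion about nontrivial wild points. The next theorem shows that the usual tameness conditions exclude them. Recall that the \textit{open core} of $\mathcal M$ is the reduct generated by the definable open sets.

\begin{theorem}\label{thm:wild}
Let $\mathcal M$ be definably complete and have a nontrivial wild point. Then its open core is not noiseless, and its theory has the tree property of the second kind.
\end{theorem}

\begin{corollary}\label{cor:classes}
The trichotomy holds at every point of a definably complete structure which is locally o-minimal, is d-minimal, has noiseless open core, is NIP, or is $\mathrm{NTP}_2$. If such a structure expands an ordered group, then either it has a field interval or every definable continuous function on an open subset of $M^n$ is generically affine.
\end{corollary}

Theorem \ref{thm:main} gives a new proof of the existence of local groups and fields in \cite{PS}. The linear case is described more precisely there, in terms of ordered vector spaces; the ultraproduct above shows that this description does not extend. The theorem also contains the dichotomy of Hieronymi and Walsberg, since a type A structure has no wild points by the strong Baire category theorem \cite[Theorem 4.1]{FHW}. For locally o-minimal structures we obtain two further results. The first is Zilber's principle, and the second is the counterpart of Fujita's structure theorem.

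\begin{theorem}\label{thm:local}
Let $\mathcal M$ be definably complete and locally o-minimal.
\begin{enumerate}
\item[(1)] There is a field interval if and only if there is a definable family $(C_u)_{u\in P}$ of one-dimensional subsets of $M^2$ such that $\dim P\geq2$ and $\dim(C_u\cap C_v)\leq0$ for $u\neq v$.
\item[(2)] If $\mathcal M$ expands an ordered group and defines a homeomorphism between a bounded and an unbounded open interval, then $M$ itself is a field interval.
\end{enumerate}
\end{theorem}

As in \cite{MPP,PS}, we recover algebraic operations by composing and adding curves and comparing their germs. The new ingredient is the construction of slopes. We have no dimension theory, and two germs need not be comparable. We work instead with families of foliations. We extract a continuous slope function from the partial order on their germs, and we integrate inequalities between slopes to show that this function detects every parameter on which the foliation depends.

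Section \ref{sec:top} treats the topology near a nontrivial point and proves Theorem \ref{thm:wild}. Section \ref{sec:slope} constructs slope functions. Theorem \ref{thm:main} is proved in Section \ref{sec:alg} and Theorem \ref{thm:local} in Section \ref{sec:local}.

Throughout, $\mathcal M$ is definably complete and parameters are allowed in definitions. Open intervals are nonempty and are written $\oi{a,b}$. A \textit{box} is a product of open intervals. The interior and boundary of $X$ are $\myint X$ and $\bd X$, and $X_p$ denotes a fiber. When a function is called strictly monotone in one variable, the direction is understood not to depend on the other variables. Unless stated otherwise, a \textit{germ} at $x$ is a germ on intervals $[x,x'\mathclose{[}$. For germs at $x$, we write $f\leq g$ if $f(t)\leq g(t)$ for all $t\geq x$ near $x$, and $f<g$ if moreover $f\neq g$.

\section{Geometry near a nontrivial point}\label{sec:top}

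\subsection{Local loops}
We recall the basic consequences of definable completeness.

\begin{proposition}[{\cite[Corollary 1.5, Propositions 1.10 and 2.2]{M}}]\label{prop:miller}
Intervals are definably connected, so definable continuous functions have the intermediate value property. The image of a closed and bounded definable set under a definable continuous map is closed and bounded. A densely ordered group with a definably complete expansion is abelian and divisible.
\end{proposition}

It follows that a definable continuous injection on an interval is strictly monotone. It also follows that, if $f(p,y)$ is definable, continuous and strictly monotone in $y$ on a box, then $(p,y)\mapsto(p,f(p,y))$ is a homeomorphism onto an open set. So $f(p,y)=c$ can be solved locally for $y$ as a definable continuous function of $(p,c)$. We use these facts without comment.

\begin{lemma}\label{lem:dini}
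Let $f$ be a definable continuous function on an interval. Suppose that, for each $t$ other than the right endpoint, there are $t'>t$ arbitrarily close to $t$ with $f(t')\geq f(t)$. Then $f$ is nondecreasing. If we can always have $f(t')>f(t)$, then $f$ is strictly increasing. The analogous statements hold for the reverse inequalities.
\end{lemma}
\begin{proof}
For $t_0<t_1$, the closed set $\{t\in[t_0,t_1]\;|\;f(t)\geq f(t_0)\}$ has a maximum, which can only be $t_1$. Under the stronger hypothesis, $f$ is constant on no open interval.
\end{proof}

\begin{lemma}\label{lem:loop}
There is a local loop at every nontrivial point.
\end{lemma}
\begin{proof}
Let $F$ witness that $a$ is nontrivial, and put $u=F(\cdot,a)$ and $v=F(a,\cdot)$. For $x,y$ near $a$, set $x*y=u^{-1}(F(x,v^{-1}(u(y))))$.
\end{proof}

Fix a nontrivial point $e$ and a local loop $*$ at $e$. The equation $x*\iota(x)=e$ defines a continuous strictly decreasing function $\iota$ near $e$, with $\iota(e)=e$. Choose $b>e$ close to $e$ and set
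\[
K=[\iota(b),b],\qquad I=\myint K,
\]
so that $*$ is defined on a neighborhood of $K^2$. The map $\rho$ which equals $\iota$ on $[e,b]$ and $\iota^{-1}$ on $[\iota(b),e]$ is a decreasing homeomorphism of $K$. We use it to reverse the direction of a variable.

For $c\in I$, the map $y\mapsto c*y$ is an increasing homeomorphism between neighborhoods of $e$ and $c$ which sends $e$ to $c$. Also, every open subinterval of a field interval is a field interval. Hence each of the following holds at all points of $I$ or at none: being wild, carrying a local group, and lying in a field interval. We refer to this as \textit{homogeneity}.

\subsection{Wild points}
The second assertion of Theorem \ref{thm:wild} is a local form of a result of And\'ujar Guerrero on uniform structures \cite{AG}. We include the short argument.

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Suppose that $e$ is wild, and let the union of the witnessing family $(X_r)_{r\in J}$ be dense in an open interval $J_0\subseteq I$. Replace $\{(r,x)\;|\;x\in X_r\}$ by its closure in $J\times M$. The new fiber over $r$ lies in the closure of every old fiber on one side of $r$, so the new family is again a monotone family of nowhere dense sets. This family and the restriction of $*$ to $K^2$ are definable in the open core.

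Suppose that the open core is noiseless; all sets used in this part of the proof are definable in it. If $X_r$ meets an open interval, then that interval contains a point of $X_r$ isolated in $X_r$ from the right. So the points which are isolated from the right in some $X_r$ are dense in $J_0$, and therefore contain a dense open subset of $J_0$. The same holds on the left. Since the $X_r$ are nested, there is an open interval $J_1\subseteq J_0$ each of whose points is an isolated point of some $X_r$.

For $\delta\in\oi{e,b}$, call $x,y\in K$ \textit{$\delta$-close} if $y<x*\delta$ and $x<y*\delta$. Let $D_\delta$ consist of those $x\in J_1$ which lie in some $X_r$ having no other point $\delta$-close to $x$. The sets $D_\delta$ grow as $\delta$ decreases, and they cover $J_1$. Distinct points of $D_\delta$ are not $\delta$-close, because the $X_r$ are nested. Thus every subset of $D_\delta$ is closed and discrete.

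Put $h(x)=\sup\{\delta\;|\;x\in D_\delta\}$. Order $J_1$ linearly by setting $x\prec y$ if $h(x)>h(y)$, or if $h(x)=h(y)$ and $x<y$. Every open subinterval $V$ of $J_1$ has a $\prec$-least element. Indeed, take $x\in V$ and $e<\delta<h(x)$. By Proposition \ref{prop:miller}, $h$ attains a maximum on $V\cap D_\delta$, and the leftmost point where it does so is $\prec$-least in $V$.

Let $T$ be the set of $z$ for which there are $x,y\in J_1$ with $x<z<y$ and $x\prec y\prec z$, such that $z$ is $\prec$-least in $\oi{x,y}$. Define $T'$ in the same way with $y\prec x\prec z$. In both cases $x$ and $y$ are the $\prec$-predecessors of $z$ nearest to $z$ on either side, so $T\cap T'=\emptyset$. Given $V$, let $x$ be $\prec$-least in $V$, let $y$ be $\prec$-least in $V\cap\oi{x,\infty}$, and let $z$ be $\prec$-least in $\oi{x,y}$. Then $z\in T$. So $T$ is dense in $J_1$, and symmetrically so is $T'$. This contradicts noiselessness.

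We turn to the tree property. For $r\in J$ and $e<u<v<b$, let $W(r,u,v)$ be the set of $x$ such that $l=\max\{y\in X_r\;|\;y\leq x\}$ exists, lies in $J_0$, and satisfies $l*u<x<l*v$. For fixed $r$, disjoint intervals $\oi{u,v}$ give disjoint sets. Let $V_1,\ldots,V_N$ be open subintervals of $J_0$. Some $X_r$ meets all of them. There are then $l_i\in X_r\cap V_i$ and $\delta\in\oi{e,b}$ with $\oi{l_i,l_i*\delta}\subseteq V_i\setminus X_r$ for all $i$. Choose $n$ disjoint intervals $\oi{u_j,v_j}$ with $e<u_j<v_j<\delta$. Each $V_i\cap W(r,u_j,v_j)$ contains the open interval $\oi{l_i*u_j,l_i*v_j}$.

Start with $J_0$ and carry out this step $n$ times, each time on all the intervals produced by the previous step. We obtain an $n\times n$ array of sets $W(r,u,v)$ in which the sets of each row are pairwise disjoint, while any choice of one set from each row has nonempty intersection. As $n$ is arbitrary, the theory has $\mathrm{TP}_2$.
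\end{proof}

\subsection{Nowhere dense sets}
\textit{From here to the end of Section \ref{sec:field} we assume that $e$ is not wild.} By homogeneity, no point of $I$ is wild.

A \textit{growing family} is a definable family $(X_\delta)_{e<\delta<b}$ of subsets of $K^n$ with $X_\delta\supseteq X_{\delta'}$ for $\delta<\delta'$. A \textit{$\Sigma$-set} is the union of a growing family of closed sets; this is a version of the $D_\Sigma$-sets of \cite{DMS}. Coordinate projections of $\Sigma$-sets are $\Sigma$-sets by Proposition \ref{prop:miller}. Here is the main example. If $Q\subseteq K^n$ is closed and definable, $L\subseteq K$ is a closed interval, and $f,g$ are definable and continuous on $Q\times L\times L$, then
\begin{equation}\label{eq:sigma}
\{(q,x)\in Q\times L\;|\;f(q,x,t)\leq g(q,x,t)\text{ for all }t\in L,\ t>x,\text{ near }x\}
\end{equation}
is a $\Sigma$-set. Indeed, requiring the inequality for all $t\in L$ with $x<t<x*\delta$ is a closed condition on $(q,x)$.

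The next proposition adapts to our setting the strong Baire category theorems of \cite{FH,FHW} and the Kuratowski--Ulam theorem of \cite{FS}.

\begin{proposition}\label{prop:baire}
The following hold for all $n,m\geq1$.
\begin{enumerate}
\item[(a)] The union of a growing family of nowhere dense subsets of $K^n$ is nowhere dense.
\item[(b)] Every $\Sigma$-set in $K^n$ has nowhere dense boundary.
\item[(c)] Let $(Y_V)$ be a definable family of nowhere dense subsets of $K^n$, indexed by the subboxes $V$ of a box in $I^m$, such that $Y_V\subseteq Y_W$ whenever $W\subseteq V$. Then $\bigcup_VY_V$ is nowhere dense.
\item[(d)] If $D\subseteq K^n\times K^m$ is definable and nowhere dense, then $D_p$ is nowhere dense for all $p$ outside a nowhere dense set.
\end{enumerate}
\end{proposition}
\begin{proof}
Assertion (a) holds for $n=1$ because no point of $I$ is wild. Assuming (a) for $n$, we prove (b), (c) and (d) for $n$, and then (a) for $n+1$.

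(b) Let $X=\bigcup X_\delta$ with $X_\delta$ closed. The sets $X_\delta\setminus\myint X$ are closed and have empty interior. So $X$ is the union of an open set and a nowhere dense set.

(c) Setting $Y_V=\emptyset$ for the remaining boxes, we may assume that $V$ ranges over all boxes in $I^m$. Taking the union over one side of $V$ at a time, we may assume that $m=1$.

Fix $\delta\in\oi{e,b}$. The $u\in K$ with $u*\delta\leq b$ form a closed interval $L$. For $u\in L$ put $V(u)=\oi{u,u*\delta}$, and let $Q(v)$ be the union of the sets $Y_{V(u)}$ with $u\in L$ and $u\leq v$. Let $v_0$ be the supremum of those $v\in L$ for which $Q(v)$ is nowhere dense; $\min L$ is one of them. By continuity there are $v_1<v_0<v_2$ and an open interval $W$ contained in $V(u)$ for all $u\in L\cap[v_1,v_2]$. Then $Q(v_2)\subseteq Q(v_1)\cup Y_W$ is nowhere dense. Hence $v_0=\max L$, and $X_\delta=\bigcup_{u\in L}Y_{V(u)}$ is nowhere dense. The $X_\delta$ form a growing family whose union contains every $Y_V$. Now apply (a).

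(d) We may assume that $D$ is closed. Apply (c) to the sets $Y_V=\{p\;|\;V\subseteq D_p\}$, which are closed and have empty interior.

Finally, let $X$ be the union of a growing family of nowhere dense sets $X_\delta\subseteq K^n\times K$, which we may take to be closed. By (d) and (a), there is a nowhere dense $E\subseteq K^n$ such that all $(X_\delta)_p$ are nowhere dense for $p\notin E$. For these $p$ the fiber $X_p$ is nowhere dense. Suppose that $X$ is dense in a box $B\times J$. For an open interval $V\subseteq J$ put $Y_V=\{p\in B\;|\;X_p\cap V=\emptyset\}$. If $L\subseteq V$ is a closed interval with interior, the projection of $X\cap(K^n\times L)$ is a $\Sigma$-set which is dense in $B$ and disjoint from $Y_V$. So $Y_V$ is nowhere dense by (b). But the $Y_V$ cover $B\setminus E$, contrary to (c).
\end{proof}

\begin{lemma}\label{lem:cont}
Let $U\subseteq I^n$ be open and $f:U\to I$ definable. If $\{f>c\}$ has nowhere dense boundary for every $c\in I$, then $f$ is continuous outside a nowhere dense set.
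\end{lemma}
\begin{proof}
Put $Y_V=\bigcap_{c\in V}\bd\{f>c\}$. If $f$ is discontinuous at $p$, some open interval $V$ lies between $f(p)$ and $f(q)$ for points $q$ arbitrarily close to $p$. Then $p\in Y_V$. Apply Proposition \ref{prop:baire}(c).
\end{proof}

\begin{lemma}\label{lem:mono}
Let $f$ be a definable continuous function from a box in $I^n$ to $M$. On some subbox, $f$ is constant or strictly monotone in each of its variables.
\end{lemma}
\begin{proof}
It suffices to treat one variable $x$. Let $A$ be the set of $(q,x)$ such that $f(q,x)\leq f(q,t)$ for all $t>x$ near $x$, and define $B$ by the reverse inequality. Locally these sets have the form \eqref{eq:sigma}, so their boundaries are nowhere dense. Hence some subbox misses $A$, misses $B$, or lies in $A\cap B$. By Lemma \ref{lem:dini}, $f$ is respectively strictly decreasing, strictly increasing or constant in $x$ there.
\end{proof}

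\begin{corollary}\label{cor:noiseless}
If $\mathcal M$ is noiseless, every definable function from an open subset of $I^n$ into $I$ is continuous outside a nowhere dense set.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:cont}, it suffices to show that every definable $X\subseteq I^n$ has nowhere dense boundary. For $n=1$ this is noiselessness. For $n>1$ consider a box $B\times J\subseteq I^{n-1}\times I$. As $V$ ranges over the open subintervals of $J$, the sets $\{p\in B\;|\;V\subseteq X_p\}$ and $\{p\in B\;|\;V\cap X_p=\emptyset\}$ cover $B$. One of them is somewhere dense by Proposition \ref{prop:baire}(c), and so has interior by induction. Thus a subbox of $B\times J$ lies in $X$ or misses $X$.
\end{proof}

\section{Geometry of families of foliations}\label{sec:slope}

\subsection{Slope functions}

\begin{definition}
Let $U\subseteq I^2$ and $P\subseteq I^k$ be boxes, and write points of $U$ as $p=(x,y)$. A \textit{family of foliations} is a definable continuous function $\varphi:U\times P\to I$ which is strictly increasing in $y$. Its \textit{leaf} $\ell_{p,u}$ through $p$ with parameter $u$ is the function defined near $x$ by
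\[
\varphi(t,\ell_{p,u}(t),u)=\varphi(p,u).
\]
Leaves through $p$ are compared as germs at $x$. The family is \textit{nondegenerate} if there is no subbox of $U\times P$ on which the germ $\ell_{p,u}$ is independent of $u$.

A \textit{slope function} on a subbox of $U\times P$ is a definable continuous function $\sigma$ from this subbox to $I$ such that
\begin{enumerate}
\item[(S1)] $\ell_{p,u}\leq\ell_{p,v}$ implies $\sigma(p,u)\leq\sigma(p,v)$;
\item[(S2)] for no $p$ is $\sigma(p,\cdot)$ constant on a nonempty open set.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:slope}
A nondegenerate family of foliations has a slope function on some subbox.
\end{proposition}
\begin{proof}
After shrinking, $\ell_{p,u}(t)$ is defined and continuous for $(p,u)$ in the closure of $U\times P$ and $t$ in the closure of the first side of $U$. Put
\[
\Omega=\{(p,u,v)\in U\times P^2\;|\;\ell_{p,u}\leq\ell_{p,v}\},
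\]
and obtain $\Omega'$ by exchanging $u$ and $v$. By \eqref{eq:sigma}, these are intersections of $\Sigma$-sets with $U\times P^2$. So the union $D$ of their boundaries in $U\times P^2$ is nowhere dense. By Proposition \ref{prop:baire}(d), we may shrink $U$ and $P$ so that
\begin{equation}\label{eq:fibers}
\{u\;|\;(p,u,v)\in D\}\text{ is nowhere dense for all }(p,v)\in U\times P.
\end{equation}

The set $\Omega\cap\Omega'$ has empty interior by nondegeneracy. The set $\Omega\cup\Omega'$ is dense. Indeed, given $(p,u,v)$, the function $t\mapsto\varphi(t,\ell_{p,v}(t),u)$ is monotone on open intervals arbitrarily close to $x$, by Lemma \ref{lem:mono}. For $t$ in such an interval and $q=(t,\ell_{p,v}(t))$, we have $(q,u,v)\in\Omega\cup\Omega'$. It follows that each point outside $D$ belongs to exactly one of $\Omega$ and $\Omega'$.

Consider the set of $(p,\xi,\eta)\in U\times P^2\times P^2$ with $(p,\xi)\in\Omega\setminus D$ and $(p,\eta)\notin\Omega\cup D$. It is open, and it is nonempty because we may take $\xi=(u,v)$ and $\eta=(v,u)$ for a suitable point $(p,u,v)\notin D$. Pass from $(p,\xi)$ to $(p,\eta)$ by changing one coordinate at a time. Each intermediate point is the image of $(p,\xi,\eta)$ under a coordinate projection, so we can choose $(p,\xi,\eta)$ such that none of them lies in $D$. We obtain two points outside $D$, one in $\Omega$ and one not, which differ in a single coordinate of $P^2$.

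Suppose first that this is a coordinate of $v$. Join the two points by a segment, parametrized through $\rho$ if necessary. We get a definable continuous path $v:[t_1,t_2]\to P$ with $t_1<t_2$ in $I$, and a box $Q$ whose closure lies in $U\times P$, such that $(p,u,v(t_1))\in\Omega$ and $(p,u,v(t_2))\notin\Omega$ for all $(p,u)\in\overline Q$. On $\overline Q$ define
\[
\sigma(p,u)=\sup\{t\in[t_1,t_2]\;|\;(p,u,v(t))\in\Omega\}.
\]
For $c\in I$, the set $\{\sigma>c\}$ is the projection of the $\Sigma$-set
\[
\{(p,u,t)\in\overline Q\times[t_1,t_2]\;|\;t>c,\ (p,u,v(t))\in\Omega\}.
\]
By Proposition \ref{prop:baire}(b) and Lemma \ref{lem:cont}, $\sigma$ is continuous on a subbox of $Q$. The point $(p,u,v(\sigma(p,u)))$ always lies in $D$, so (S2) follows from \eqref{eq:fibers}. By transitivity, $\ell_{p,u}\leq\ell_{p,u'}$ implies $\sigma(p,u)\geq\sigma(p,u')$. Thus $\rho\circ\sigma$ is a slope function.

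If the two points differ in a coordinate of $u$, we make the same construction with $\Omega'$ in place of $\Omega$. Then $\sigma$ itself is a slope function.
\end{proof}

At a single point, (S1) gives little information, since germs may be incomparable and distinct germs may have equal slopes. Applying it along a whole leaf gives much more.

\begin{lemma}\label{lem:integrate}
Let $\sigma$ be a slope function on $U\times P$.
\begin{enumerate}
\item[(1)] If $\sigma(p,u)<\sigma(p,v)$, then $\ell_{p,u}<\ell_{p,v}$.
\item[(2)] If $\sigma$ is independent of the coordinate $u_i$, then the germ $\ell_{p,u}$ is independent of $u_i$ on some subbox.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be the restriction of a leaf $\ell_{p,v}$ to an interval $[x,x']$ over which its graph lies in $U$.
\medskip

\textbf{Claim.} If $\sigma(q,u)<\sigma(q,v)$ for all $q$ on the graph of $\gamma$, then the function $t\mapsto\varphi(t,\gamma(t),u)$ is strictly increasing.
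\medskip

Let $t<x'$ and $q=(t,\gamma(t))$. The germ of $\gamma$ at $t$ is $\ell_{q,v}$, and $\ell_{q,v}\not\leq\ell_{q,u}$ by (S1). So there are $t'>t$ arbitrarily close to $t$ with $\gamma(t')>\ell_{q,u}(t')$, that is, with $\varphi(t',\gamma(t'),u)>\varphi(q,u)$. The claim follows from Lemma \ref{lem:dini}.

(1) By continuity of $\sigma$, the claim applies when $x'$ is close to $x$.

(2) By Lemma \ref{lem:mono} and (S2), we may shrink the box so that $\sigma$ is strictly monotone in some $u_j$. Let $u,v\in P$ differ only in the $i$-th coordinate, let $p\in U$, and fix $\gamma$ as above. By moving $u_j$, we find $u'$ arbitrarily close to $u$ such that
\[
\sigma(q,u')<\sigma(q,u)=\sigma(q,v)\quad\text{for all }q\in U.
\]
The claim gives $\varphi(t,\gamma(t),u')\geq\varphi(p,u')$ on $[x,x']$, and this interval does not depend on $u'$. Letting $u'$ tend to $u$, we get $\ell_{p,u}\leq\ell_{p,v}$. The reverse inequality follows by symmetry.
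\end{proof}

\subsection{Composition of leaves}
Call a family of foliations \textit{increasing} if it is strictly decreasing in its first variable. Its leaves are then strictly increasing.

\begin{proposition}\label{prop:compose}
Let $X,Y,Z,R,S$ be open subintervals of $I$. Let $\varphi(x,y,r)$ on $X\times Y\times R$ and $\psi(y,z,s)$ on $Y\times Z\times S$ be nondegenerate increasing families, with leaves $h_{x,y,r}$ and $g_{y,z,s}$. On some subbox of $X\times Y\times Z\times R\times S$ there is a definable continuous function $\tau$, strictly monotone in $r$ and in $s$, such that
\[
\tau(x,y,z,r,s)<\tau(x,y,z,r',s')\ \Longrightarrow\ g_{y,z,s}\circ h_{x,y,r}<g_{y,z,s'}\circ h_{x,y,r'}.
\]
\end{proposition}
\begin{proof}
For $\omega=(x,y,z,r,s)$, let $k_\omega$ be the germ $g_{y,z,s}\circ h_{x,y,r}$. Both factors are invertible germs. So by nondegeneracy there is no box on which $k_\omega$ is independent of $r$, and none on which it is independent of $s$.

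We realize the $k_\omega$ as leaves in two ways. In the \textit{first chart} we replace the coordinate $y$ by $c=\psi(y,z,s)$. On any box in this chart, $\varphi(x,y,r)$ becomes a family of foliations of the $(x,z)$-plane with parameters $(r,s,c)$, and its leaf at $\omega$ is $k_\omega$. In the \textit{second chart} we replace $y$ by $d=\varphi(x,y,r)$. Then $\psi(y,z,s)$ becomes a family of foliations of the $(x,z)$-plane with parameters $(r,s,d)$, and its leaf at $\omega$ is again $k_\omega$. Varying $r$ alone has the same meaning in the first chart as in the original coordinates. The same is true of $s$ and the second chart.

The first family is therefore nondegenerate, and has a slope function $\tau$ on a box of the first chart. Conditions (S1) and (S2) refer only to the germs $k_\omega$ and to the projection $\omega\mapsto(x,z)$. Hence $\tau$ is also a slope function for the second family, on every box of the second chart within its domain.

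By Lemma \ref{lem:mono}, choose a box in the original coordinates on which $\tau$ is constant or strictly monotone in each of $r$ and $s$. Lemma \ref{lem:integrate}(2) in the first chart excludes constancy in $r$, and in the second chart it excludes constancy in $s$. The required implication is Lemma \ref{lem:integrate}(1) in the first chart.
\end{proof}

\section{Groups and fields}\label{sec:alg}

\subsection{Local groups and pencils}
All computations in a local group take place so close to the identity that the finitely many terms involved are defined and obey the group laws. We begin with a local version of \cite[Proposition 2.2]{M}. A function $\lambda$ is \textit{additive} if $\lambda(x+y)=\lambda(x)+\lambda(y)$ whenever $x$, $y$ and $x+y$ are in its domain.

\begin{lemma}\label{lem:abelian}
\leavevmode
\begin{enumerate}
\item[(1)] A local loop which is associative near its identity is a local group.
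\item[(2)] Let $+$ be a local group with identity $0$. Let $\lambda$ be definable, continuous and additive on a small interval $\oi{-\varepsilon,\varepsilon}$, with values near $0$. If $\lambda$ vanishes at a nonzero point, then $\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the associative local loop multiplicatively, with identity $o$. Elements near $o$ have inverses. Squaring is continuous and strictly increasing, so each $x>o$ near $o$ has a unique square root, which lies in $\oi{o,x}$.

Let $c>o$ be near $o$. Let $H\subseteq[o,c]$ be a closed definable set which contains $o$ and another point, and is closed under square roots and under products not exceeding $c$. We claim that $H=[o,c]$. The set $H\setminus\{o\}$ has no least element, so its infimum is $o$. Given $x\in[o,c]$, let $m=\max(H\cap[o,x])$. If $m<x$, then $m<mh<x$ for some $h\in H$, which is impossible. This proves the claim.

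(1) Let $H=\{x\in[o,c]\;|\;xc=cx\}$, which contains $c$. If $y^2\in H$, then $cyc^{-1}$ and $y$ have the same square, so $y\in H$. The claim gives $H=[o,c]$. Thus any two elements slightly above $o$ commute, and their inverses commute with them and with each other.

(2) The zero set of $\lambda$ is symmetric and closed under halving. Apply the claim to its intersection with $[0,c]$ for $c<\varepsilon$ close to $\varepsilon$.
\end{proof}

Let $G$ be a group with a partial order invariant under left and right multiplication. A \textit{pencil} is a map $\alpha$ from an open interval to $G$ such that $\alpha(r)<\alpha(r')$ for $r<r'$. We say that $g\in G$ has \textit{$\alpha$-slope} $r$ if
\[
\alpha(r_1)\leq g\leq\alpha(r_2)\quad\text{whenever }r_1<r<r_2.
\]
It suffices to check this for $r_1,r_2$ near $r$. An element has at most one $\alpha$-slope, and $\alpha(r)$ has $\alpha$-slope $r$.

\begin{lemma}\label{lem:pencil}
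Let $\alpha:R\to G$ and $\beta:S\to G$ be maps on open intervals, with $\beta(o)=1$ for some $o\in S$. Let $\tau:R\times S\to M$ be definable, continuous and strictly increasing in each variable, and suppose that
\[
\tau(r,s)<\tau(r',s')\ \Longrightarrow\ \beta(s)\alpha(r)<\beta(s')\alpha(r').
\]
Then $\alpha$ and $\beta$ are pencils, and the following hold.
\begin{enumerate}
\item[(1)] For each $r_0\in R$ there is a definable increasing homeomorphism $\theta$ between neighborhoods of $r_0$ and $o$, with $\theta(r_0)=o$, such that for $r$ in its domain an element $g$ has $\alpha$-slope $r$ if and only if $g\alpha(r_0)^{-1}$ has $\beta$-slope $\theta(r)$.
\item[(2)] There is a local group $\oplus$ at $o$ such that, for $s,t$ near $o$, if $g$ and $h$ have $\beta$-slopes $s$ and $t$, then $gh$ has $\beta$-slope $s\oplus t$ and $g^{-1}$ has $\beta$-slope $\ominus s$.
\end{enumerate}
\end{lemma}
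\begin{proof}
Taking $s=s'$ or $r=r'$ shows that $\alpha$ and $\beta$ are pencils. If $g$ has $\beta$-slope $s$ and $h$ has $\alpha$-slope $r$, then
\begin{equation}\label{eq:squeeze}
\begin{aligned}
\tau(r,s)<\tau(r',s')&\ \Longrightarrow\ gh\leq\beta(s')\alpha(r'),\\
\tau(r,s)>\tau(r',s')&\ \Longrightarrow\ gh\geq\beta(s')\alpha(r').
\end{aligned}
\end{equation}
For the first implication, choose $r_2>r$ and $s_2>s$ with $\tau(r_2,s_2)<\tau(r',s')$, and use $gh\leq\beta(s_2)\alpha(r_2)$. The second is symmetric.

(1) Define $\theta$ by $\tau(r,o)=\tau(r_0,\theta(r))$. For the forward implication, apply \eqref{eq:squeeze} to the product $1\cdot g$ with $r'=r_0$. For the converse, apply it to the product $(g\alpha(r_0)^{-1})\cdot\alpha(r_0)$ with $s'=o$.

(2) Fix $r_0$ and $\theta$, and define $s\oplus t$ by
\[
\tau(\theta^{-1}(t),s)=\tau(r_0,s\oplus t).
\]
This is a local loop at $o$. By (1), $h\alpha(r_0)$ has $\alpha$-slope $\theta^{-1}(t)$. Applying \eqref{eq:squeeze} to $g\cdot(h\alpha(r_0))$ with $r'=r_0$ shows that $gh$ has $\beta$-slope $s\oplus t$. Computing the slope of $\beta(s)\beta(t)\beta(u)$ in two ways, we see that $\oplus$ is associative near $o$. It is a local group by Lemma \ref{lem:abelian}(1).

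If $t>\ominus s$ is near $o$, then $\beta(t)g$ has $\beta$-slope $t\oplus s>o$. Hence $\beta(t)g\geq1$, that is, $g^{-1}\leq\beta(t)$. The case $t<\ominus s$ is symmetric.
\end{proof}

\subsection{Construction of a group}

\begin{theorem}\label{thm:group}
There is a local group at $e$.
\end{theorem}
\begin{proof}
By homogeneity, it suffices to find a local group at some point of $I$. For $(x,y,s)$ in a small box around $(e,e,e)$, let $\varphi(x,y,s)$ be the solution $c$ of
\[
s*(c*x)=y.
\]
This is an increasing family of foliations. Its leaves are the maps $L_s\circ L_c$, where $L_c(x)=c*x$.
\medskip

\textbf{Case 1.} The family $\varphi$ is nondegenerate.

The increasing family $\psi(y,z,s)=\rho(\varphi(z,y,s))$ is also nondegenerate, since its leaves are the inverses of those of $\varphi$. Apply Proposition \ref{prop:compose}, fix $(x,y,z)$ in the resulting box, and omit it from the notation. Reversing $r$ or $s$ by $\rho$ if necessary, we may assume that $\tau(r,s)$ is increasing in both variables.

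Let $G$ be the group, under composition, of germs at $y$ of definable continuous strictly increasing functions fixing $y$. Its partial order is invariant on both sides. Choose $(r_0,o)$ in the domain of $\tau$, and put
\[
\alpha(r)=h_r\circ h_{r_0}^{-1},\qquad\beta(s)=g_o^{-1}\circ g_s.
\]
The hypotheses of Lemma \ref{lem:pencil} hold, so there is a local group at $o$.
\medskip

\textbf{Case 2.} On some box, the germs of the leaves are independent of $s$.

Choose $(x_0,y_0,s_0)$ in this box and put $c_0=\varphi(x_0,y_0,s_0)$. Let $X$ be a small open interval around $x_0$, and let $(c,s)$ be near $(c_0,s_0)$. The function $x\mapsto\varphi(x,s*(c*x),s_0)$ has a constant germ at each point of $X$. By Lemma \ref{lem:dini} it is constant on $X$. Writing $m(c,s)$ for its value, we have
\begin{equation}\label{eq:closed}
L_s\circ L_c=L_{s_0}\circ L_{m(c,s)}\quad\text{on }X.
\end{equation}
The function $m$ is continuous and strictly increasing in $s$, and $m(c_0,s_0)=c_0$.

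Put $o=c_0*x_0$. For $v$ near $o$, let $T_v=L_c\circ L_{c_0}^{-1}$, where $c*x_0=v$. Then $T_v(o)=v$ and $T_o$ is the identity, so $w\cdot v=T_w(v)$ is a local loop at $o$. By \eqref{eq:closed} with $c=c_0$, each $T_w$ with $w$ near $o$ has the form $L_{s_0}^{-1}\circ L_s$ with $s$ near $s_0$. Hence, for $v,w$ near $o$,
\[
T_w\circ T_v=L_{s_0}^{-1}\circ L_s\circ L_c\circ L_{c_0}^{-1}=L_{m(c,s)}\circ L_{c_0}^{-1}
\]
on a neighborhood of $o$ independent of $v$ and $w$. The right side is $T_{w'}$ for some $w'$, and evaluation at $o$ gives $w'=w\cdot v$. So the loop is associative near $o$, and Lemma \ref{lem:abelian}(1) applies.
\end{proof}

\subsection{Construction of a field}\label{sec:field}
The field will come from germs of endomorphisms. This device is familiar from the o-minimal theory \cite{LP,PS}.

\begin{lemma}\label{lem:endo}
Let $+$ be a local group with identity $0$ and let $R$ be an open interval. Let $(r,t)\mapsto\lambda_r(t)$ be definable and continuous on $R\times\oi{-\varepsilon,\varepsilon}$, with $\varepsilon$ small and with values near $0$. If the functions $\lambda_r$ are additive and pairwise distinct, then $R$ contains a field interval.
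\end{lemma}
\begin{proof}
Let $\Lambda$ be the ring, under addition and composition, of two-sided germs at $0$ of definable continuous additive functions. By Lemma \ref{lem:abelian}(2), a nonzero element has constant sign to the right of $0$. It is therefore strictly monotone and invertible. So $\Lambda$ is an ordered division ring, whose positive elements are the strictly increasing germs.

By the same lemma, for $r\neq r'$ the function $\lambda_r-\lambda_{r'}$ has constant nonzero sign on $\oi{0,\varepsilon}$. Thus $r\mapsto\lambda_r(t)$ is injective for each $t>0$, and $r\mapsto\lambda_r$ is a strictly monotone map into $\Lambda$. Its image is convex. Indeed, if $\lambda_{r_1}<\mu<\lambda_{r_2}$ and $t>0$ is small, then $\mu(t)=\lambda_r(t)$ for some $r$ by the intermediate value property, and then $\mu=\lambda_r$.

Fix $r_0\in R$. For a suitable sign and some $\kappa>0$ in $\Lambda$, the map
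\[
\eta(r)=\pm\kappa^{-1}(\lambda_r-\lambda_{r_0})
\]
is an increasing bijection from an open subinterval $R'$ of $R$ onto $\{\mu\in\Lambda\;|\;|\mu|<1\}$. So $j(r)=\eta(r)(1-|\eta(r)|)^{-1}$ is an increasing bijection from $R'$ onto $\Lambda$. The germs $j(r)$ are represented by a definable family of functions, and equality of germs is a first-order condition. Hence the operations of $\Lambda$ pull back to definable operations on $R'$.

The positive elements of this ordered division ring form a definably complete densely ordered group, so multiplication is commutative by Proposition \ref{prop:miller}. Polynomials are definable and continuous, and thus have the intermediate value property. The field is therefore real closed.
\end{proof}

Now let the fixed loop be an arbitrary local group $+$ at $e$. Write $0=e$, so that $I=\oi{-b,b}$, and take $b$ small. Put $I_0=\oi{-b/4,b/4}$.

\begin{theorem}\label{thm:field}
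Suppose that some definable continuous function $f$ from an open subset of $I_0^n$ into $I_0$ is not generically affine. Then $e$ lies in a field interval.
\end{theorem}
\begin{proof}
For $x\in I$, let $G_x$ be the partially ordered abelian group of germs at $x$ of definable continuous functions vanishing at $x$. For a function $F$ of two variables, let $F_{x,s}\in G_x$ be the germ of $F(\cdot,s)-F(x,s)$.
\medskip

\textbf{Step 1.} There is a definable continuous $F:X\times S_0\to I_0$ on a box in $I_0^2$, strictly increasing in $x$, such that for each $x$ the germs $F_{x,s}$ are pairwise distinct.

Take a box at no point of which $f$ is affine. Write $t^{(i)}$ for the tuple with $t$ in the $i$-th place and $0$ elsewhere, and let $\Delta_i(u)$ be the germ at $0$ of $t\mapsto f(u+t^{(i)})-f(u)$. Suppose that all $\Delta_i$ were constant on a subbox. By Lemma \ref{lem:dini}, the functions $t\mapsto f(u+t^{(i)})-f(u'+t^{(i)})$ would be constant as long as both arguments stay in that subbox. Changing one coordinate at a time, we would find that $f$ is affine there.

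So there are $i$ and a box $B$ such that $\Delta_i$ is constant on no subbox of $B$. The family of foliations $y-f(u+x^{(i)})$ with parameter $u$ is then nondegenerate, on any box where $y\in I_0$ and $u+x^{(i)}\in B$. Take such a box with all coordinates in $I_0$. By Proposition \ref{prop:slope}, Lemma \ref{lem:mono} and (S2), on a subbox there is a slope function which is strictly monotone in some $u_j$. Put $s=u_j$, fix the other coordinates of $u$, and let $F(x,s)=f(u+x^{(i)})$. The germs $F_{x,s}$ are pairwise distinct by Lemma \ref{lem:integrate}(1). In particular $F$ is constant in $x$ on no box. By Lemma \ref{lem:mono}, after shrinking and possibly replacing $F$ by $-F$, it is strictly increasing in $x$.
\medskip

\textbf{Step 2.} We add slopes.

Consider the family $z-F(y,s)-F(y,t)$ for $(y,z)\in X\times I_0$, with parameters $(s,t)$. Its leaves $z+F_{y,s}+F_{y,t}$ are independent of $s$ on no box, and likewise for $t$. By Proposition \ref{prop:slope} and Lemmas \ref{lem:mono} and \ref{lem:integrate}(2), on some box $Y\times Z\times S\times T$ it has a slope function $\sigma$ which is strictly monotone in $s$ and in $t$. Fix the value of $z$ in $\sigma$, choose $s_0\in S$ and $o\in T$, and put
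\[
A(y,s)=F(y,s)-F(y,s_0),\qquad B(y,t)=F(y,t)-F(y,o).
\]
Reversing the parameter of $A$ or of $B$ if necessary, we may assume that $\sigma$ is increasing in $s$ and $t$. By Lemma \ref{lem:integrate}(1), for every $y\in Y$,
\begin{equation}\label{eq:add}
\sigma(y,s,t)<\sigma(y,s',t')\ \Longrightarrow\ A_{y,s}+B_{y,t}<A_{y,s'}+B_{y,t'}.
\end{equation}
In particular $A_{y,s}>0$ for all $y\in Y$ and $s>s_0$. By Lemma \ref{lem:dini}, $A(y,s)$ is strictly increasing in $y$ for $s>s_0$.
\medskip

\textbf{Step 3.} We let composition act on slopes.

Apply Proposition \ref{prop:compose} to $y-F(x,r)$ on $X\times Y\times S_0$ and to $z-A(y,s)$ on $Y\times Z\times\{s\in S\;|\;s>s_0\}$. Both families are increasing and nondegenerate. Fix $(x,y,z,r_1,s_1)$ in the resulting box, and write $h_r$ and $\tau(r,s)$ as before. Put
\[
\alpha(s)=A_{y,s}\quad(s\in S),\qquad\beta(t)=B_{y,t}\quad(t\in T),\qquad\Psi_r(g)=g\circ h_r\circ h_{r_1}^{-1}.
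\]
Each $\Psi_r$ is an automorphism of the ordered group $G_y$, and $\Psi_{r_1}$ is the identity. For $(r,s)$ and $(r',s')$ near $(r_1,s_1)$ we have
\begin{equation}\label{eq:mult}
\tau(r,s)<\tau(r',s')\ \Longrightarrow\ \Psi_r\alpha(s)<\Psi_{r'}\alpha(s').
\end{equation}
By \eqref{eq:add}, Lemma \ref{lem:pencil} applies to $\alpha$ and $\beta$. Let $\oplus$ be the resulting local group at $o$. From now on, \textit{slope} without a prefix means $\beta$-slope.

Since $\alpha$ is a pencil, \eqref{eq:mult} shows that $\tau$ is increasing in $s$. Define $m$ near $(r_1,s_1)$ by $\tau(r,s)=\tau(r_1,m(r,s))$. It is continuous and strictly monotone in $r$, and $m(r_1,s_1)=s_1$. If $g$ has $\alpha$-slope $s$, then $\Psi_rg$ has $\alpha$-slope $m(r,s)$. Indeed, for $s'$ slightly above $m(r,s)$, choose $s_2>s$ with $\tau(r,s_2)<\tau(r_1,s')$. Then $\Psi_rg\leq\Psi_r\alpha(s_2)<\alpha(s')$. The lower bound is symmetric.

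Let $\theta$ be given by Lemma \ref{lem:pencil}(1) at $s_1$. For $r$ near $r_1$,
\begin{equation}\label{eq:const}
\Psi_r\alpha(s_1)-\alpha(s_1)\text{ has slope }c(r):=\theta(m(r,s_1)),
\end{equation}
and $c$ is injective. If $g$ has slope $t$ near $o$, then $g+\alpha(s_1)$ has $\alpha$-slope $\theta^{-1}(t)$. Hence $\Psi_r(g+\alpha(s_1))-\alpha(s_1)$ has slope $\theta(m(r,\theta^{-1}(t)))$. Subtracting \eqref{eq:const}, we find that $\Psi_rg$ has slope
\[
\lambda_r(t):=\theta(m(r,\theta^{-1}(t)))\ominus c(r).
\]
This function is definable and continuous on a small box $R\times T'$ around $(r_1,o)$, with $T'$ symmetric for $\oplus$, and its values are near $o$. Taking $g=\beta(t)+\beta(t')$ shows that each $\lambda_r$ is additive for $\oplus$.
\medskip

\textbf{Step 4.} The functions $\lambda_r$, $r\in R$, are pairwise distinct.

Suppose that $\lambda_r=\lambda_{r'}$, and put $\Phi=\Psi_r-\Psi_{r'}$. The elements of slope $o$ form a subgroup $N$ of $G_y$, and $\Phi g\in N$ whenever $g$ has a slope in $T'$. The set
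\[
C=\{s\in S\;|\;\Phi\alpha(s)\in N\}
\]
is definable, since membership is expressed by inequalities between germs from definable families. Let $s\in S$. By Lemma \ref{lem:pencil}(1) at $s$, the element $\alpha(s')-\alpha(s)$ has a slope in $T'$ for all $s'$ near $s$. For these $s'$ we have $\Phi\alpha(s')-\Phi\alpha(s)\in N$. So $C$ is open and closed in $S$. It contains $s_0$ because $\alpha(s_0)=0$. Hence $C=S$, and $\Phi\alpha(s_1)$ has slope $o$. By \eqref{eq:const} this slope is $c(r)\ominus c(r')$, so $r=r'$.

By Lemma \ref{lem:endo}, $R$ contains a field interval. Since $R\subseteq I$, homogeneity finishes the proof.
\end{proof}

\subsection{The trichotomy}

\begin{lemma}\label{lem:lines}
Let $f$ be a definable continuous function of three variables which is strictly monotone in the second and affine at $(u,v,x)$ for some local group. Then there is $(u',v')\neq(u,v)$ such that $f(u',v',\cdot)=f(u,v,\cdot)$ near $x$.
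\end{lemma}
\begin{proof}
For $u'\neq u$ near $u$, choose $v'$ near $v$ with $f(u',v',x)=f(u,v,x)$. The two functions then have the same value at $x$ and the same increments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both (2) and (3) imply that $a$ is nontrivial. They exclude each other. Otherwise the interval in (2) would contain a field interval, with operations $\oplus$ and $\otimes$, and $(u\otimes x)\oplus v$ would be affine somewhere. By Lemma \ref{lem:lines}, two distinct lines would then share a segment.

Let $a$ be nontrivial. By Lemma \ref{lem:loop} and Theorem \ref{thm:group}, there is a local group at $a$. If (3) fails, Theorem \ref{thm:field} gives (2) for every local group at $a$, with the interval $I_0$. The assertion about noiseless structures follows from Corollary \ref{cor:noiseless}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
Locally o-minimal and d-minimal structures have noiseless open core, and NIP implies $\mathrm{NTP}_2$. So in all cases Theorem \ref{thm:wild} shows that no nontrivial point is wild. At a trivial point, (1) holds and (2) and (3) fail. For an ordered group without a field interval, (2) holds at $0$ for the given addition. Any continuous function can be moved, near any point, into the interval of (2) by translating its arguments and values.
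\end{proof}

\section{Geometry of locally o-minimal structures}\label{sec:local}

Let $\mathcal M$ be definably complete and locally o-minimal. The dimension of a nonempty definable set is the largest $d$ such that some coordinate projection of it to $M^d$ has interior. We need the following results of Fujita, Kawakami and Komine.

\begin{proposition}[{\cite[Theorem 2.3, Propositions 2.4, 2.8 and 2.11]{FKK}}]\label{prop:fkk}
\leavevmode
\begin{enumerate}
\item[(1)] A definable function on an interval is constant or strictly monotone near each point outside a closed discrete set.
\item[(2)] If a finite union of definable sets has interior, then one of them has interior.
\item[(3)] If all fibers of a definable surjection $X\to Y$ have dimension $d$, then $\dim X=\dim Y+d$.
\item[(4)] A definable set of dimension $d$ contains, after a permutation of coordinates, the graph of a definable continuous map on a box in $M^d$.
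\end{enumerate}
\end{proposition}

Assertion (4) is obtained from a piece of dimension $d$ in a decomposition into quasi-special submanifolds. By (1), (2) and Lemma \ref{lem:dini}, the conclusion of Lemma \ref{lem:mono} now holds for boxes anywhere in $M^n$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
(1) The nonvertical lines over a field interval form a family of the required kind. Conversely, let $(C_u)_{u\in P}$ be given. By Proposition \ref{prop:fkk}(4), we may pass to a subfamily and assume that $P$ is a box in $M^2$. The set $\{(u_1,u_2,x,y)\;|\;(x,y)\in C_u\}$ has dimension $3$. So it contains a graph on which one coordinate is a continuous function of the other three. We may take this function to be constant or strictly monotone in each variable.

No $C_u$ has interior. Hence one of $x$ and $y$, say $y$, is the dependent coordinate or a variable in which the function is strictly monotone. Solving for it, we obtain a definable continuous $f(u_1,u_2,x)$ on a box such that the graph of $f(u,\cdot)$ lies in $C_u$. Shrink the box so that $f$ is constant or strictly monotone in each variable. Distinct curves share no arc, so $f$ is strictly monotone in $u_1$ and $u_2$. There are then $u\neq v$ and $x$ with $f(u,x)=f(v,x)$, so $f$ is not constant in $x$ either.

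Choose a point of the box, and let $a$ be the value of $f$ there. The three partial maps of $f$ at this point are homeomorphisms onto neighborhoods of $a$. Using them as coordinates, we may assume that $f$ is defined near $(a,a,a)$ and $f(a,a,a)=a$. Thus $a$ is nontrivial. By Lemma \ref{lem:lines}, case (2) of the trichotomy would make two distinct curves share an arc. So $a$ lies in a field interval by Corollary \ref{cor:classes}.

(2) By restricting, reflecting and translating the given homeomorphism, we obtain a definable increasing homeomorphism $f:[0,c\mathclose{[}\to[0,\infty\mathclose{[}$. We can make $c$ as small as we like by passing to a final segment and translating again.

Suppose that there is no field interval. Then $f$ is generically affine on $\oi{0,c}$ by Corollary \ref{cor:classes}. By local o-minimality at $c$, we may assume that it is affine at every point of $\oi{0,c}$. The two-sided germ of $t\mapsto f(x+t)-f(x)$ at $0$ is locally constant in $x$, and so is constant by definable connectedness. Hence $f(x+c/2)-f(x)$ is locally constant, and thus constant, on $\oi{0,c/2}$. But it tends to $\infty$ as $x$ tends to $c/2$, a contradiction.

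So there is a field interval. After a translation, $\oi{-c,c}$ is a field interval for all small $c>0$. The odd extension of $f$ is an increasing bijection from $\oi{-c,c}$ onto $M$, and it carries the field structure to $M$.
\end{proof}

\end{document}
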